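\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\dOm}{\partial\Omega}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cy}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gaN}{\gamma_{{}_N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\WF}{\operatorname{WF}}

\begin{document}

\title[One-spectrum uniqueness via Hadamard-type formulas]{One-spectrum uniqueness theorems\\ via Hadamard-type formulas}
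\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om\subset\R^d$, $d\ge2$, be a Baire generic star-shaped domain of class $C^m$, with $m$ finite. We prove two inverse spectral theorems whose only data are the Dirichlet eigenvalues. First, the spectrum of $-\Delta+V$ on $\Om$ determines every smooth symmetric matrix potential $V$ up to conjugation by a constant orthogonal matrix. In particular, no two distinct smooth scalar potentials on $\Om$ are isospectral. Second, the spectrum determines the boundary distance function within the class of smooth metrics for which $\dOm$ is strictly convex. As a consequence, it determines the density of a simple inhomogeneous membrane. The proofs combine a Hadamard-type formula of arbitrary order, high frequency asymptotics of the Dirichlet-to-Neumann kernel, and a counting argument.
\end{abstract}

\maketitle

\section{Introduction}

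The purpose of this paper is to show that, on most star-shaped domains in dimension $d\ge2$, one Dirichlet spectrum determines the potential of a Schr\"odinger operator. The potential may be matrix valued, and apart from smoothness nothing is assumed about it.

On an interval this is false. Borg's theorem \cite{B} needs two spectra, and the potentials with a given Dirichlet spectrum form an infinite dimensional manifold \cite{PT}. The multidimensional Borg--Levinson theorems \cite{NSU,I,BK} use the normal derivatives of the eigenfunctions in addition to the eigenvalues. Results based on the eigenvalues alone have required special geometry. Flat tori and rectangles were studied by Eskin, Ralston and Trubowitz \cite{ERT,ER}. The closest predecessor of our first theorem is due to Guillemin and Kazhdan \cite{GK} and, in all dimensions, Croke and Sharafutdinov \cite{CS}: on a closed negatively curved manifold with simple length spectrum, the eigenvalues determine a smooth scalar potential. Ceki\'c and Lefeuvre \cite{CL} obtained related results for connections by means of traces of holonomies. See \cite{DH} for a survey. We know of no earlier example of a bounded Euclidean domain on which the spectrum separates all smooth potentials.

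Our starting point is the paper of Latushkin and Sukhtayev \cite{LS}. For matrix potentials on a star-shaped domain they computed two derivatives of the eigenvalues under dilation, and identified the first derivative with the Maslov crossing form. We differentiate in $n$ directions supported on disjoint pieces of the boundary. The result is a sum of traces of products of Dirichlet-to-Neumann kernels. At high frequency these traces contain iterated integrals of $V$ along closed polygons inscribed in the domain. The polygons need not obey the law of reflection, so no information on periodic billiard orbits is required.

In this way any fixed pair of inequivalent potentials can be separated by a small deformation of the boundary. The main difficulty is that there are uncountably many pairs, and one domain must separate all of them. We resolve it by counting. A boundary of class $C^m$ carries many more patterns of small bumps than there are smooth potentials distinguishable at the corresponding accuracy. If every pattern admitted an isospectral pair, then essentially the same pair would serve all the vertices of an $n$-dimensional box of patterns. The Hadamard-type formula rules this out. Metric entropy was used in inverse problems by Mandache \cite{M}, in order to prove instability; the existence of the box goes back to Erd\H{o}s \cite{E}.

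Section \ref{s2} contains the hypotheses and the statements. In Section \ref{s3} we derive the variation formula and the facts on polygons and rays that we need. The theorems are proved in Section \ref{s4}, with two asymptotic lemmas postponed to its end.

{\bf Notations.} We write $\tr$ for the trace of a matrix, $\Tr$ for the trace of an operator, $\top$ for transposition, and $\nu$ for the outer unit normal. A dot denotes the derivative in a deformation parameter. A set is \emph{residual} if it contains a countable intersection of open dense sets. The symbol $O(j^{-\infty})$ means $O(j^{-r})$ for every $r$.

\section{Assumptions and main results}\label{s2}

For $1\le m\le\infty$ let $\cR^m$ be the set of positive functions in $C^m(S^{d-1})$, with the $C^m$ topology. This is a Baire space, and restrictions of polynomials are dense in it. We consider the eigenvalue problem
\begin{equation}\label{evp}
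-\operatorname{div}(a\nabla u)+Vu=\lambda\mu u\ \text{ in }\Om,\qquad u=0\ \text{ on }\dOm,
\end{equation}
for $u\colon\Om\to\mathbb{C}^N$, where the second order term acts on each component.

\begin{hypothesis}\label{hyp}
Throughout, $d\ge2$, and
\begin{itemize}
\item[(i)] $\Om=\Om_\rho=\{s\omega:\omega\in S^{d-1},\ 0\le s<\rho(\omega)\}$ for some $\rho\in\cR^m$;
\item[(ii)] the coefficients $P=(a,\mu,V)$ are real and $C^\infty$ near $\overline\Om$; the $d\times d$ matrix $a$ is symmetric and positive definite, $\mu>0$, and $V$ is a symmetric $N\times N$ matrix.
\end{itemize}
We treat two types of coefficients:
\begin{itemize}
\item[(S)] Schr\"odinger operators: $a=I$, $\mu=1$, and $N$ is arbitrary;
\item[(M)] inhomogeneous media: $N=1$ and $V=0$.\hfill$\Diamond$
\end{itemize}
\end{hypothesis}

The eigenvalues of \eqref{evp}, in increasing order and with multiplicities, are denoted by $\lambda_j(\rho,P)$. We call $P_1$ and $P_2$ \emph{asymptotically isospectral} on $\Om_\rho$ if
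\begin{equation*}
\lambda_j(\rho,P_1)-\lambda_j(\rho,P_2)=O(j^{-\infty}).
\end{equation*}

\begin{theorem}[One spectrum determines the potential]\label{tA}
Let $1\le m<\infty$. There is a residual set of $\rho\in\cR^m$ with the following property. For every $N$ and any two smooth symmetric $N\times N$ potentials, the operators $-\Delta+V_1$ and $-\Delta+V_2$ are asymptotically isospectral on $\Om_\rho$ if and only if there is a constant orthogonal matrix $O$ such that
\[
V_2(x)=OV_1(x)O^\top\quad\text{for all }x\in\Om_\rho .
\]
For $N=1$ the conclusion is $V_1=V_2$.
\end{theorem}

The residual set does not depend on the potentials. For $m\ge2$ it contains strictly convex domains arbitrarily close to a ball.

For coefficients of type (M), let $g=\mu a^{-1}$ be the travel time metric, and let $d_g(x,y)$ be the infimum of the $g$-lengths of curves in $\overline\Om$ joining $x$ and $y$. Every Laplace--Beltrami operator is of this type.

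\begin{theorem}[One spectrum determines the travel times]\label{tB}
Let $2\le m<\infty$. There is a residual set of $\rho\in\cR^m$ with the following property. If $P_1,P_2$ of type {\rm(M)} are asymptotically isospectral on $\Om_\rho$, and $\dOm_\rho$ has positive definite second fundamental form for both $g_1$ and $g_2$, then $d_{g_1}=d_{g_2}$ on $\dOm_\rho\times\dOm_\rho$.
\end{theorem}

\begin{corollary}[Hearing the density]\label{cor}
In Theorem \ref{tB} let $a_1=a_2=I$. Suppose that every maximal $g_1$-geodesic in $\overline\Om$ is a shortest curve between two boundary points, as is the case for a simple metric. Then $\mu_1=\mu_2$ in $\Om$.
\end{corollary}

Infinitely smooth domains are allowed if the potentials are taken from a class fixed in advance.

\begin{theorem}[Smooth domains]\label{tC}
Let $\mathcal S$ be a countable union of compact sets of symmetric matrix potentials in $C_c^\infty(\R^d)$. For a residual set of $\rho\in\cR^\infty$, any two potentials in $\mathcal S$ of the same size, whose $j$-th eigenvalues on $\Om_\rho$ coincide for all large $j$, are conjugate on $\Om_\rho$ by a constant orthogonal matrix.
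\end{theorem}

For instance, $\mathcal S$ may consist of the compactly supported Gevrey potentials of all orders. This covers all potentials that are analytic near $\overline\Om$.

\begin{remark}
Some genericity is necessary, since $V$ and $V\circ\Phi$ are isospectral for every symmetry $\Phi$ of $\Om$. In Corollary \ref{cor} the finiteness of $m$ is necessary as well. Indeed, on a strictly convex planar domain of class $C^\infty$, conformal automorphisms $\Phi$ near the identity give smooth simple densities $|\Phi'|^2$ isospectral to the density $1$, cf.\ \cite{G}. We do not know whether Theorem \ref{tA} holds for $m=\infty$ without the restriction made in Theorem \ref{tC}.\hfill$\Diamond$
\end{remark}

\section{Preliminaries: Hadamard-type formulas and inscribed polygons}\label{s3}

For integers $r,A$ let $\cC(r,A)$ be the set of triples $P$ on $\R^d$ such that $a-I$, $\mu-1$ and $V$ are supported in $|x|\le A$, the $W^{r,\infty}$ norms of $a,\mu,V$ are at most $A$, and $a\ge I/A$, $\mu\ge1/A$. The size $N$ is fixed. This set is compact in $C^{r-1}$. Coefficients as in Hypothesis \ref{hyp} have an extension which, for every $r$, belongs to some $\cC(r,A)$.

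The following convention is essential. A number is \emph{universal} if it depends only on $d$, $m$ and the integer parameters $n,p,j,M,\alpha$ of the statement at hand. It does not depend on the domain, on $r$, or on $A$. \emph{All exponents in our estimates are universal, and $r$ is assumed to exceed a universal threshold.} Multiplicative constants $C,c>0$ may depend on the domain and the other fixed data, but they are uniform in $P\in\cC(r,A)$.

\subsection{The Dirichlet-to-Neumann kernel}
Let $\rho\in\cR^\infty$ and $\gaN u=\nu\cdot a\nabla u$. The Dirichlet-to-Neumann map $\Lambda(\zeta)$ sends $f$ to $\gaN u$, where $u$ solves the differential equation in \eqref{evp} with $\lambda=\zeta$ and $u=f$ on $\dOm$. Its kernel off the diagonal is denoted by $K(x,y;\zeta)=K(y,x;\zeta)^\top$.

Put $\tau=A+2$ and $\Pi=\{z:\operatorname{Im}z\ge\tau\}$. We always write $\zeta=z^2$ and regard functions of $\zeta$ as functions on $\Pi$. On $\partial\Pi$ we write $z=k+i\tau$. The spectrum lies in $[-A^2,\infty)$, so its distance from $\zeta$ is at least $1$. If $X,Y\subset\dOm$ are disjoint and closed, then local elliptic regularity and Cauchy's estimates give, for $z\in\Pi$,
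\begin{equation}\label{crude}
\|\partial_\zeta^jK\|_{C^1(X\times Y)}\le C|z|^{c_0},\qquad 0\le j\le d+1 .
\end{equation}

A holomorphic function $F$ of polynomial growth on $\Pi$ has the form $\int e^{izt}f(t)\,dt$, where $f$ is a distribution supported in $t\ge0$. We call $\operatorname{supp}f$ the \emph{time support} of $F$. The time support of a product lies in the sum of the time supports. For $\chi\in C_c^\infty(\R)$ the transform of $\chi f$ is
\[
(\chi\star F)(z)=\frac1{2\pi}\int_\R\widehat\chi(\kappa)F(z-\kappa)\,d\kappa,
\qquad \widehat\chi(\kappa)=\int e^{i\kappa t}\chi(t)\,dt .
\]
This operation preserves bounds by positive or negative powers of $|z|$. If the time support of $F$ lies in $[\ell,\infty)$, then by the Paley--Wiener and Phragm\'en--Lindel\"of theorems
\begin{equation}\label{PL}
|F|\le C|z|^{c}\ \text{ on }\Pi\quad\text{implies}\quad |F|\le C|z|^{c}e^{-\ell(\operatorname{Im}z-\tau)}\ \text{ on }\Pi .
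\end{equation}
By finite speed of propagation, $K(x,y)$ has time support in $[d_g(x,y),\infty)$.

For type (S) we also use the Born expansion. Let $R$ and $R_0$ be the Dirichlet resolvents of $-\Delta+V$ and $-\Delta$ at $\zeta$. Put $u_0=-(\gaN R_0)^\top f$ and $u_j=-R_0Vu_{j-1}$, and let $K_j$ be the kernel of $f\mapsto\gaN u_j$. It is $j$-linear in $V|_\Om$ and has time support in $[|x-y|,\infty)$. With $c_1$ depending only on $d$, we have on $X\times Y$
\begin{equation}\label{born}
\Big|K-\sum_{j<J}K_j\Big|\le C_J|z|^{c_1-J}.
\end{equation}
Indeed, the remainder is the kernel of $f\mapsto\gaN(-R_0V)^J(I-RV)u_0$. By elliptic regularity and duality, $\gaN(R_0V)^d$ maps $L^2(\Om)$ to $C(\dOm)$, and $f\mapsto(R_0V)^du_0$ maps measures to $L^2(\Om)$, both with polynomially bounded norms. Each of the other factors $R_0V$ has norm $O(|z|^{-1})$ on $L^2(\Om)$ and commutes with $I-RV$. This proves \eqref{born} for $J\ge2d$. For smaller $J$ it follows in the same way as \eqref{crude}.

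\subsection{A Hadamard-type formula of arbitrary order}
Fix $\rho\in\cR^\infty$ and $q=d+1$. For $h$ small in $C^1(S^{d-1})$ define
\[
Z(h,P;\zeta)=\sum_j\big(\lambda_j(\rho+h,P)-\zeta\big)^{-q}.
\]

\begin{lemma}\label{lZ}
Fix $n$. On a neighborhood of $0$ in $C^1(S^{d-1})$, independent of $z\in\Pi$, the Fr\'echet derivatives $D_h^jZ$, $j\le n+1$, exist and are bounded by $C|z|^c$. Moreover, $|Z(h,P;\zeta)-Z(h,P';\zeta)|\le C|z|^c\|P-P'\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Pull \eqref{evp} back to $\Om_\rho$ by the map $x\mapsto(1+(h/\rho)(x/|x|))x$. Its Jacobian matrix is a bounded affine function of $(h,\nabla h)$. We obtain a pencil $\mathcal A_h-\zeta\mathcal M_h\colon H^1_0\to H^{-1}$ whose coefficients are $C^{n+1}$ functions of $h$ with values in $L^\infty$. Its inverse has norm at most $C|z|^2$. The multiplication operator $\mathcal M_h$ and its derivatives lie in the Schatten class of order $q$, because $q>d/2$. Now $Z=\Tr\big((\mathcal A_h-\zeta\mathcal M_h)^{-1}\mathcal M_h\big)^q$. Every term in a derivative or difference of this expression retains at least $q$ Schatten class factors, and both claims follow.
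\end{proof}

For $n\ge2$ distinct boundary points put
\begin{equation}\label{W}
W(x_1,\dots,x_n;\zeta)=\prod_{l=1}^n(\nu\cdot a\nu)(x_l)^{-1}\sum_{\cy}
\tr\big[K(x_1,x_{\cy^{n-1}(1)})\cdots K(x_{\cy(1)},x_1)\big],
\end{equation}
where $\cy$ runs over the $n$-cycles of $\{1,\dots,n\}$. The deformation $\rho+t\varphi$ has normal velocity $v=\varphi(\omega)\,\omega\cdot\nu$ at the point $\rho(\omega)\omega$.

\begin{lemma}\label{lH}
Let $\varphi_1,\dots,\varphi_n\in C^\infty(S^{d-1})$ have disjoint supports, and let $v_1,\dots,v_n$ be their normal velocities. Then
\begin{equation}\label{had}
D_h^nZ(0,P;\zeta)[\varphi_1,\dots,\varphi_n]=\frac{(-1)^n}{(q-1)!}\int_{(\dOm)^n}\partial_\zeta^qW(x;\zeta)\prod_{l=1}^nv_l(x_l)\,dS(x_l).
\end{equation}
\end{lemma}

\begin{proof}
By continuity we may assume that $P$ is smooth. Put $\tilde v_l=v_l/(\nu\cdot a\nu)$. By Hadamard's formula \cite{GS,He}, the derivatives in the direction $\varphi_1$ of the eigenvalues issuing from a given eigenvalue are the eigenvalues of the form $-\int\tilde v_1|\gaN u|^2\,dS$ on its eigenspace. For dilations this is the crossing form in \cite[Corollary 2.4]{LS}. Let $e_j$ be eigenfunctions orthonormal in $L^2(\mu\,dx)$. Then
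\[
\partial_\zeta^q\Lambda=-q!\sum_j(\lambda_j-\zeta)^{-q-1}\,\gaN e_j\otimes\gaN e_j .
\]
The series converges in trace norm, since $\|\gaN e_j\|_{L^2}\le C(1+|\lambda_j|)$ and $q-1>d/2$. Hence
\begin{equation}\label{first}
D_hZ[\varphi_1]=-\frac1{(q-1)!}\Tr\big(\tilde v_1\,\partial_\zeta^q\Lambda\big).
\end{equation}
This identity also holds on the nearby smooth domains. After a smooth pull-back, $\partial_\zeta^q\Lambda$ depends smoothly on the deformation parameters in trace norm.

Now move the boundary in the direction $\varphi_l$, and let $f$ be supported away from the moving part. The derivative $\dot u$ of the solution with boundary value $f$ solves the same equation. Differentiating the condition $u=0$ on the moving part gives $\dot u=-\tilde v_l\gaN u$ on $\dOm$. Therefore $\dot\Lambda=-\Lambda\tilde v_l\Lambda$ between parts of the boundary that do not move. Apply this rule to \eqref{first} for $l=2,\dots,n$. Each step inserts the index $l$, with a minus sign, at every possible place of each existing cycle. This yields \eqref{had}.
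\end{proof}

\subsection{Polygons and traces}
Here $\rho\in\cR^1$. A \emph{chord} is a segment whose interior lies in $\Om$ and which meets $\dOm$ transversally at both ends. Being a chord is stable under small changes of the endpoints and $C^1$-small changes of $\rho$. An \emph{$n$-gon} is a closed path made of $n\ge3$ chords; its vertices may repeat. For a path $\gamma$ parametrized by arc length put $X_0=I$ and
\[
X_j(V,\gamma)=\int_{s_1<\dots<s_j}V(\gamma(s_j))\cdots V(\gamma(s_1))\,ds .
\]
We also put $T_j^V(y_1,\dots,y_j)=\tr\big[V(y_j)\cdots V(y_1)\big]$.

\begin{lemma}\label{lP}
Let $V_1,V_2$ be continuous symmetric potentials of the same size which are not conjugate on $\Om$ by a constant orthogonal matrix. Then there is a least $p\ge1$ such that $T_p^{V_1}\not\equiv T_p^{V_2}$ on $\Om^p$, and there is a polygon $\gamma$ with $\tr X_p(V_1,\gamma)\ne\tr X_p(V_2,\gamma)$.
\end{lemma}

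\begin{proof}
The first assertion is classical. Each potential defines a representation of the free real algebra generated by the points of $\Om$. It is semisimple, because the generators act by symmetric matrices. If all the traces agree, the two representations are equivalent: $SV_1=V_2S$ with $S$ constant and invertible. Transposing shows that $S^\top S$ commutes with $V_1$. Then $O=S(S^\top S)^{-1/2}$ is an orthogonal conjugation.

Next, any two boundary points can be joined by a chain of chords. Indeed, by Sard's theorem every boundary point is an endpoint of a chord. By stability the classes of mutually joinable points are open, and $\dOm$ is connected.

Suppose that $\tr X_p$ is the same for $V_1$ and $V_2$ on all polygons. Given chords $c_1,\dots,c_p$, choose a polygon which visits their initial points in this order. For $E\subset\{1,\dots,p\}$ let $\gamma_E$ be the polygon obtained by inserting a round trip along $c_l$ for each $l\in E$. The series $\sum_j\eps^jX_j$ is multiplicative under concatenation, and for the round trip along $c_l$ it equals $I+2\eps X_1(V,c_l)+O(\eps^2)$. Consequently,
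\[
\sum_E(-1)^{p-|E|}\tr X_p(V,\gamma_E)=2^p\int_{c_1\times\dots\times c_p}T_p^V .
\]
Thus $T=T_p^{V_1}-T_p^{V_2}$ has zero integral over every product of chords. By Sard's theorem, almost every line in a given direction meets $\Om$ in a finite union of chords. So the Fourier transform of $T1_{\Om^p}$ vanishes on $\theta_1^\perp\times\dots\times\theta_p^\perp$ for all directions $\theta_l$. Since $d\ge2$, it vanishes identically, a contradiction.
\end{proof}

\subsection{Generalized rays}
We use the theorem of Melrose and Sj\"ostrand \cite{MS} in the form of \cite[Theorem 24.5.3]{Ho}. The class $\mathcal N$ of normally regular distributions and the set $\WF_b$ are defined in \cite[Section 18.3]{Ho}. Both are invariant under diffeomorphisms. Extendible solutions of noncharacteristic equations with right-hand side in $\mathcal N$ belong to $\mathcal N$, and $\WF_b(u)$ contains the wave front sets of the boundary traces of $u\in\mathcal N$.

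\begin{theorem}[\cite{MS,Ho}]\label{tMS}
Let $\mathcal P$ be a scalar second order operator with smooth coefficients whose principal symbol is a real nondegenerate quadratic form, on a manifold with noncharacteristic boundary. Let $u,f\in\mathcal N$, $\mathcal Pu=f$, and let $u_b$ be the boundary value of $u$. Outside $\WF_b(f)\cup\WF(u_b)$, the set $\WF_b(u)$ is a union of maximally extended compressed generalized bicharacteristics.
\end{theorem}

For $\partial_t^2-\Delta$ on $\R\times\overline\Om$ the projections of these curves to $\overline\Om$ are called \emph{generalized rays}. They have unit speed. For distinct $x,y\in\dOm$ let $\cL(x,y)$ be the set of lengths of the generalized rays from $y$ to $x$. We recall two facts from \cite[Section 24.3]{Ho}. Bounded families of generalized bicharacteristics are relatively compact, and their limits are generalized bicharacteristics; in particular, the graph of $\cL$ is closed. Also, if no line has contact of infinite order with $\dOm$, then a generalized ray of finite length consists of finitely many segments and geodesic arcs of $\dOm$.

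\begin{lemma}\label{lR}
Let $\rho$ be a polynomial. Every $n$-gon can be approximated by $n$-gons with distinct vertices $x_1,\dots,x_n$ whose length $L(x)=\sum_l|x_{l+1}-x_l|$ has the following properties:
\begin{itemize}
\item[(a)] its tangential gradient in each $x_l$ is nonzero;
\item[(b)] $L(x)\notin\sum_l\cL(x_{\cy(l)},x_l)$ for every $n$-cycle $\cy$ other than $l\mapsto l\pm1$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that each $\cL(x,y)$ is countable. The boundary is compact and analytic, so no line has contact of infinite order with it. Fix the number and the types of the pieces of a ray. The initial points, velocities and lengths of the pieces satisfy analytic equations, which say that consecutive pieces meet on $\dOm$ with equal tangential velocities and that the ends are $y$ and $x$. The solution set is a countable union of connected manifolds. On each of them the total length is constant, by the first variation formula.

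We now show that (a) and (b) hold almost everywhere in the open set of $n$-gons with distinct vertices. If (a) fails at $x_l$, then $x_{l-1}$ and $x_l$ determine $x_{l+1}$ by reflection. This is a null set.

For a cycle $\cy$ as in (b), some two consecutive indices, say $1$ and $2$, are not neighbors in $\cy$. Fix $x_3,\dots,x_n$. Failure of (b) then means that $|x_1-x_2|\in E_1(x_1)+E_2(x_2)$, where $E_1,E_2$ have countable values and Borel graphs. By the Lusin--Novikov theorem \cite[Theorem 18.10]{K}, such a graph is a countable union of graphs of Borel functions. If (b) failed on a set of positive measure, we would have $|x_1-x_2|=f_1(x_1)+f_2(x_2)$ on a set $E$ of positive measure. By transversality, the mixed tangential Hessian of $|x_1-x_2|$ is nondegenerate. Locally we can therefore choose coordinate curves for $x_1$ and $x_2$ along which the mixed second derivative does not vanish. By Fubini's theorem, $E$ contains the four corners of a nondegenerate rectangle in a product of two such curves. The alternating sum over these corners is nonzero for $|x_1-x_2|$ and zero for $f_1+f_2$, a contradiction.
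\end{proof}

\section{The proofs of the main results}\label{s4}

\subsection{The counting argument}
For a pair $\mathbf P=(P_1,P_2)$ let $D=W_1-W_2$ be the difference of the functions \eqref{W}.

\begin{definition}
Let $\rho\in\cR^\infty$, and let $n\ge2$, $\alpha\ge1$ be integers. A set $\cK\subset\cC(r,A)^2$ is \emph{$(n,\alpha)$-detectable} on $\Om_\rho$ if there are distinct points $x^0_1,\dots,x^0_n\in\dOm$ and a function $\chi\in C_c^\infty(0,\infty)$ with the following property. For every large integer $Q$ there are boundary points $x_{l,s}$, $1\le l\le n$, $1\le s\le Q$, within distance $C/Q$ of $x_l^0$, such that for all $\mathbf P\in\cK$ and all nonzero vectors $b_1,\dots,b_n\in\{0,\pm1\}^Q$ the function
\begin{equation}\label{B}
B=\sum_{s_1,\dots,s_n}b_{1,s_1}\cdots b_{n,s_n}\,D(x_{1,s_1},\dots,x_{n,s_n};\zeta)
\end{equation}
satisfies $\sup_{|k|\le Q^\alpha}|(\chi\star B)(k+i\tau)|\ge Q^{-\alpha}$.\hfill$\Diamond$
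\end{definition}

\begin{lemma}\label{lC}
Let $m<\infty$. There is a universal $r_*=r_*(d,m,n,\alpha)$ with the following property. If $r\ge r_*$ and $\cK\subset\cC(r,A)^2$ is $(n,\alpha)$-detectable on $\Om_\rho$, then there are smooth functions $h\ge0$, arbitrarily small in $C^m$, such that no pair in $\cK$ satisfies
\begin{equation}\label{close}
|\lambda_j(\rho+h,P_1)-\lambda_j(\rho+h,P_2)|\le Aj^{-r}\quad\text{for all }j .
\end{equation}
\end{lemma}

\begin{proof}
Below $Q$ is large, $z=k+i\tau$ with $|k|\le2Q^\alpha$, and $\alpha_1,\dots,\alpha_4$ are universal exponents chosen in this order.

{\em Step 1.} We claim that
\begin{equation}\label{S}
S:=\sup_{|k|\le2Q^\alpha}|\partial_\zeta^qB|\ge Q^{-\alpha_1}.
\end{equation}
Let $B_0$ be the Taylor polynomial of $B$ in $\zeta$, of degree $q-1$, at $\zeta=-\tau^2$. Its time support lies in $\{0\}$, so $\chi\star B_0=0$. Integrating $q$ times gives $|B-B_0|\le CSQ^{2q\alpha}$ for $|k|\le2Q^\alpha$. For the remaining $k$, \eqref{crude} gives $|B-B_0|\le CQ^n|k|^c$. Since $\widehat\chi$ decays rapidly, detectability implies $Q^{-\alpha}\le CSQ^{2q\alpha}+O(Q^{-\infty})$, and \eqref{S} follows.

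{\em Step 2.} Let $w=Q^{-\alpha_2}$. Choose smooth functions $\varphi_{l,s}\ge0$ with $\|\varphi_{l,s}\|_{C^m}\le Cw^{-m-d}$, whose normal velocities have integral $1$ and are supported within distance $w$ of $x_{l,s}$. Let $\eta=Q^{-\alpha_3}$. To a \emph{pattern} $e=(e_1,\dots,e_n)\in(\{0,1\}^Q)^n$ we assign
\[
h_e=\eta\sum_{l,s}e_{l,s}\varphi_{l,s},\qquad\text{so that}\qquad\|h_e\|_{C^m}\le C\eta Qw^{-m-d}.
\]
A \emph{box} is a set of patterns of the form $\prod_l\{e_l^0,e_l^1\}$ with $e_l^0\ne e_l^1$ for all $l$. Put $b_l=e_l^1-e_l^0$ and $F(h,\mathbf P)=Z(h,P_1;\zeta)-Z(h,P_2;\zeta)$. By Lemmas \ref{lZ} and \ref{lH} and by \eqref{crude}, the alternating sum of $F(h_e,\mathbf P)$ over the vertices of the box equals
\[
\frac{(-\eta)^n}{(q-1)!}\Big(\partial_\zeta^qB+O\big(Q^nw|z|^c\big)\Big)+O\big(|z|^c(\eta Qw^{-m-d})^{n+1}\big).
\]
Choose $\alpha_2$, and then $\alpha_3$, so that both errors are $o(\eta^nQ^{-\alpha_1})$ and $\|h_e\|_{C^m}\to0$. By \eqref{S}, for every box and every $\mathbf P\in\cK$,
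\begin{equation}\label{lower}
\sup_{|k|\le2Q^\alpha}\Big|\sum_{e\in\mathrm{box}}\pm F(h_e,\mathbf P)\Big|\ge c\,\eta^nQ^{-\alpha_1}.
\end{equation}

{\em Step 3.} Suppose that for every pattern $e$ some $\mathbf P_e\in\cK$ satisfies \eqref{close} with $h=h_e$. Let $\eps=Q^{-\alpha_4}$ and $J=\eps^{-1/r}$. By the entropy estimate of Kolmogorov and Tikhomirov \cite{KT}, the set $\cC(r,A)^2$ can be divided into at most $\exp(C\eps^{-d/r})$ cells of $L^\infty$-diameter at most $\eps$. Divide $\R$ into intervals of length $\eps$. Color the pattern $e$ by the cell containing $\mathbf P_e$, and by the intervals containing the eigenvalues with indices $j\le J$ of its two members on $\Om_{\rho+h_e}$. If $r\ge2d\alpha_4$, the number of colors is at most
\[
\exp(C\eps^{-d/r})(CJ/\eps)^{2J}\le\exp(CQ^{1/2}).
\]
So some color class has density $\delta\ge\exp(-CQ^{1/2})$. Choose all the $e_l^0,e_l^1$ independently and uniformly in $\{0,1\}^Q$. By $n$ applications of the Cauchy--Schwarz inequality, all $2^n$ resulting patterns lie in this class with probability at least $\delta^{2^n}$. The probability that $e_l^0=e_l^1$ for some $l$ is at most $n2^{-Q}$, which is smaller. Hence there is a box of one color.

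Let $e^0$ be one of its vertices and $\mathbf P=\mathbf P_{e^0}$. For each vertex $e$,
\[
F(h_e,\mathbf P)=F(h_e,\mathbf P_e)+O(\eps|z|^c)=F(h_{e^0},\mathbf P)+O(\eps|z|^c).
\]
The first equality is Lemma \ref{lZ}. For the second, the terms with $j\le J$ are compared by means of the coloring. The terms with $j>J$ are small by \eqref{close}, since then $Aj^{-r}\le A\eps$. In both cases we use $\sum_j|\lambda_j-\zeta|^{-q-1}\le C|z|^c$. Thus the alternating sum over the box is $O(\eps Q^{c\alpha})$. For large $\alpha_4$ this contradicts \eqref{lower}. None of the exponents depends on $r$, so the condition $r\ge2d\alpha_4$ is a universal threshold.
\end{proof}

\subsection{Detectable families and conclusion of the proofs}
The next two lemmas are proved in Subsections \ref{s43} and \ref{s44}. In both, $\rho\in\cR^\infty$ and $x^0\ne y^0$ are boundary points. The estimates are uniform for boundary points $x,y$ near $x^0,y^0$.

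\begin{lemma}\label{lA}
Let $P\in\cC(r,A)$ be of type {\rm(S)}, let $j,M\ge0$, and let $z=k+i\tau$.

{\rm(i)} If the support of $\chi\in C_c^\infty(\R)$ is disjoint from $\cL(x^0,y^0)$, then $\chi\star K_j(x,y)=O(|z|^{-M})$.

{\rm(ii)} Let $[y^0,x^0]$ be a chord, and let $\chi$ equal $1$ near its length and have sufficiently small support. Then, as $k\to+\infty$,
\[
\chi\star K_j(x,y)=e^{ik|x-y|}\,k^{(d+1)/2}(2ik)^{-j}\big(\beta(x,y)X_j(V,[y,x])+O(k^{-1})\big),
\]
where $\beta$ is a continuous nonvanishing scalar function independent of $V$ and $j$.
\end{lemma}

\begin{lemma}\label{lB}
Let $P$ range over a compact subset of $\cC(r,A)$ consisting of coefficients of type {\rm(M)} for which $\dOm$ has positive definite second fundamental form. There is $c_2=c_2(d)$ such that $|K(x,y;-\sigma^2)|\ge c\,\sigma^{-2c_2}e^{-\sigma d_g(x,y)}$ for all large $\sigma$.
\end{lemma}

\begin{lemma}\label{lS}
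Let $\rho$ be a polynomial, $\gamma$ an $n$-gon in $\Om_\rho$, and $p\ge1$. Let $\cK\subset\cC(r,A)^2$ consist of pairs of type {\rm(S)} such that
\[
T_j^{V_1}=T_j^{V_2}\ \text{ on }\Om_\rho^j\ \text{ for }j<p,\qquad|\tr X_p(V_1,\gamma)-\tr X_p(V_2,\gamma)|\ge c>0 .
\]
Then $\cK$ is $(n,\alpha)$-detectable on $\Om_\rho$, with $\alpha$ depending only on $n$ and $p$.
\end{lemma}

\begin{proof}
The traces $\tr X_p$ are equicontinuous functions of the vertices. After decreasing $c$ we may therefore assume that the vertices $x^0=(x^0_1,\dots,x^0_n)$ of $\gamma$ are as in Lemma \ref{lR}. Let $\chi$ equal $1$ near $L(x^0)$ and have small support. We claim that for $x$ near $x^0$ and $k\to+\infty$,
\begin{equation}\label{Das}
\chi\star D(x)=k^{n(d+1)/2-p}e^{ikL(x)}\big(\beta_{\mathbf P}(x)+O(k^{-1})\big),\qquad c\le|\beta_{\mathbf P}(x)|\le C .
\end{equation}

By \eqref{born} we may replace each kernel in \eqref{W} by a universal number of its Born terms. For a fixed cycle, the trace of a product of terms $K_{j_1},\dots,K_{j_n}$ is a linear functional of $T_j^V|_{\Om^j}$, where $j=\sum j_l$; here $T_j^V$ is viewed as a finite sum of tensor products of scalar functions. Hence all terms with $j<p$ cancel in $D$.

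Consider a cycle as in Lemma \ref{lR}(b). Using cutoffs in time, split each factor into three parts. The first has time support close to the corresponding set $\cL(x^0_{\cy(l)},x^0_l)$. The second has compact time support disjoint from that set, and the third has time support beyond $L(x^0)+1$. Products containing a second part are negligible by Lemma \ref{lA}(i), with a universal $M$. The remaining products have time support disjoint from $\operatorname{supp}\chi$.

The two cycles $l\mapsto l\pm1$ contribute equally, by the symmetry of $K$. Each factor has time support in $[|x_{l+1}-x_l|,\infty)$. So, if $\operatorname{supp}\chi$ is small enough, we can cut off each factor as in Lemma \ref{lA}(ii) without changing the result. Multiply the asymptotic formulas. The terms with $j>p$ are of lower order, and the terms with $j=p$ add up to $\tr X_p$ of the polygon, times a nonvanishing scalar factor. Finally, applying $\chi\star$ multiplies the leading term by $\chi(L(x))=1$. This proves \eqref{Das}.

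By Lemma \ref{lR}(a) there are boundary curves $y_l(t)$, with $y_l(0)=x_l^0$, along which $L$ has nonzero derivative. Put $x_{l,s}=y_l(sQ^{-2l})$. Suppose that two multi-indices $(s_1,\dots,s_n)$ first differ in position $l$. That position changes $L$ by at least $cQ^{-2l}$, and the later ones change it by $O(Q^{-2l-1})$. Thus the $Q^n$ lengths occurring in \eqref{B} are $cQ^{-2n}$-separated. Let $L_*$ be one of them which has a nonzero coefficient. Multiply $\chi\star B$ by $k^{p-n(d+1)/2}e^{-ikL_*}$ and average over $Q^{4n}\le k\le2Q^{4n}$. By \eqref{Das} the result is $\pm\beta_{\mathbf P}+O(Q^{-n})$. Therefore $|\chi\star B|\ge cQ^{-4np}$ somewhere on this interval, and $\alpha=4np+1$ will do.
\end{proof}

\begin{lemma}\label{lM}
Let $\rho_*\in\cR^2$, and let $\mathbf P_*$ be a smooth pair of type {\rm(M)}. Suppose that $\dOm_{\rho_*}$ has positive definite second fundamental form for $g_1$, and that $d_{g_1}<d_{g_2}$ at some pair of boundary points. Then there are a $C^2$ neighborhood $\cO$ of $\rho_*$ and a $C^1$ neighborhood $\cU$ of $\mathbf P_*$ among pairs of type {\rm(M)} such that $\overline\cU\cap\cC(r,A)^2$ is $(2,\alpha)$-detectable on $\Om_\rho$ for every smooth $\rho\in\cO$. Here $\alpha$ depends only on $d$, and $\cO,\cU$ do not depend on $r,A$.
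\end{lemma}

\begin{proof}
By strict convexity, a shortest $g_1$-curve between distinct boundary points is a geodesic with interior in $\Om$, transversal at both ends. The function $d_{g_1}$ is Lipschitz on $\dOm\times\dOm$. Where it is differentiable, its gradient determines the end directions of a shortest curve, so that curve is unique. The pairs joined by such a geodesic normal to $\dOm$ at one end form a null set. We can therefore choose a pair with $d_{g_1}<d_{g_2}$ whose shortest curve is unique and is normal at neither end.

By compactness, for all nearby $\rho$, $\mathbf P$ and endpoints, every shortest curve has nearly the same end directions, and $d_{g_2}\ge d_{g_1}+c$. This defines $\cO$ and $\cU$. Fix a smooth $\rho\in\cO$. By the first variation formula there are short boundary curves $y_1,y_2$, independent of $\mathbf P$, such that $d_{g_1}(y_1(t_1),y_2(t_2))$ increases in each variable at a rate at least $c$. Put $x_{l,s}=y_l(sQ^{-2})$. Let $\chi\in C_c^\infty(0,\infty)$ equal $1$ near the closure of the set of all values of $2d_{g_1}$ that occur.

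Given $b_1,b_2$, let $s_l$ be the least index with $b_{l,s_l}\ne0$, and put $\ell=2d_{g_1}(x_{1,s_1},x_{2,s_2})$. For $n=2$ the function $W$ is a positive multiple of $K^2$. By Lemma \ref{lB}, the term $W_1(x_{1,s_1},x_{2,s_2})$ of \eqref{B} is at least $c\sigma^{-4c_2}e^{-\sigma\ell}$ at $z=i\sigma$. All other terms of \eqref{B}, as well as $B-\chi\star B$, have time support in $[\ell+cQ^{-2},\infty)$. Take $\sigma=Q^3$. By \eqref{crude} and \eqref{PL}, the function $G=e^{-i\ell z}(\chi\star B)$ satisfies
\[
|G(i\sigma)|\ge c\sigma^{-4c_2},\qquad |G(z)|\le CQ^2|z|^{2c_0}\ \text{ on }\Pi .
\]
Represent $z^{-2c_0-2}G(z)$ at $z=i\sigma$ by its Cauchy integral over $\partial\Pi$. The part $|k|>Q^\alpha$ is $O(Q^{2-\alpha})$. Thus
\[
cQ^{-3(4c_2+2c_0+2)}\le C\sup_{|k|\le Q^\alpha}|\chi\star B|+CQ^{2-\alpha},
\]
which gives detectability for a sufficiently large $\alpha=\alpha(d)$.
\end{proof}

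\begin{proof}[Proof of Theorems \ref{tA} and \ref{tB}]
Conjugate potentials are clearly isospectral. For the other assertions, fix the type of the coefficients and $N$. Let $\cO$ run over a countable base of $\cR^m$. Let $\cU$ run over a countable base, for the $C^1$ norm, of the pairs of this type which equal $(I,1,0)$ outside a compact set. Let $p,n,\alpha,r,A$ be positive integers. For $\rho\in\cO$ put
\[
\cK_\rho=\big\{\mathbf P\in\overline\cU\cap\cC(r,A)^2:\ T_j^{V_1}=T_j^{V_2}\text{ on }\Om_\rho^j\text{ for }j<p\big\}.
\]
Call these data \emph{admissible} if $r\ge r_*(d,m,n,\alpha)$ and $\cK_\rho$ is $(n,\alpha)$-detectable on $\Om_\rho$ for every polynomial $\rho\in\cO$. For admissible data let $\mathcal E$ be the set of $\rho\in\cO$ for which some pair in $\cK_\rho$ satisfies \eqref{close} with $h=0$.

The set $\mathcal E$ is closed in $\cO$, by compactness of $\cC(r,A)$ and continuity of the eigenvalues. If it had interior points, one of them would be a polynomial $\rho$. For $h\ge0$ we have $\Om_{\rho+h}\supset\Om_\rho$, and so $\cK_{\rho+h}\subset\cK_\rho$. Lemma \ref{lC} then gives arbitrarily small $h$ with $\rho+h\notin\mathcal E$, a contradiction. Hence $\mathcal E$ is nowhere dense. There are countably many sets $\mathcal E$, also when $N$ varies, so the complement of their union is residual.

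It remains to show that any $\rho_*$ admitting a counterexample $\mathbf P_*$ lies in one of these sets. For Theorem \ref{tA}, take $p$ and an $n$-gon from Lemma \ref{lP}. The polygon persists, with the two traces a fixed distance apart, for $(\rho,\mathbf P)$ in some basic neighborhood $\cO\times\overline\cU$. Lemma \ref{lS} supplies $\alpha$. For Theorem \ref{tB}, interchange $P_1,P_2$ if necessary and use Lemma \ref{lM}, with $p=1$ and $n=2$. In either case choose $r$ above the universal thresholds. Only then choose $A$, so large that $\mathbf P_*\in\cC(r,A)^2$ and \eqref{close} holds on $\Om_{\rho_*}$. The data are admissible, and $\rho_*\in\mathcal E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use Croke's argument \cite{C}. Let $f=(\mu_2/\mu_1)^{1/2}$. By Theorem \ref{tB}, the integral of $f$ along each maximal $g_1$-geodesic is at least its $g_1$-length. By Santal\'o's formula, the mean of $f$ with respect to the $g_1$-volume is at least $1$. By Weyl's law the two volumes are equal, so the mean of $f^d$ is $1$. Since $d\ge2$, Jensen's inequality forces $f=1$.
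\end{proof}

\begin{proof}[Proof of Theorem \ref{tC}]
Repeat the proof of Theorem \ref{tA} in $\cR^\infty$, with the following changes. Replace $\cC(r,A)$ by a finite union $\mathcal S_0$ of the given compact sets. Replace \eqref{close} by equality of the eigenvalues for $j>j_0$. Call the data admissible if the hypotheses of Lemma \ref{lS} hold for $\cK_\rho$ and some $n$-gon, for each polynomial $\rho\in\cO$. If $\mathcal E$ has interior points, then for some finite $m$ it contains all smooth functions that are $C^m$-close to some polynomial. Choose $r$ above the thresholds for this $m$. For large $A$ we have $\mathcal S_0\subset\cC(r,A)$, and equality for $j>j_0$ implies \eqref{close}. Lemma \ref{lC} again gives a contradiction.
\end{proof}

\subsection{The proof of Lemma \ref{lA}}\label{s43}
In the time domain, $K_j(\cdot,y)$ is the normal derivative of $u_j$, where
\begin{equation}\label{wave}
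(\partial_t^2-\Delta)u_0=0,\qquad(\partial_t^2-\Delta)u_l=-Vu_{l-1}\quad(l\ge1).
\end{equation}
All $u_l$ vanish in the past, $u_0$ has boundary value $\delta(t)\delta_y$ times the identity matrix, and the other $u_l$ have boundary value zero. We must ensure that only a universal number of derivatives of $V$ is used. For this reason we apply Theorem \ref{tMS} to an auxiliary problem which does not contain $V$.

{\em Step 1. Proof of (i).} Write each factor $V$ as a Fourier integral. Then
\begin{equation}\label{four}
K_j=(2\pi)^{-dj}\int_{\R^{dj}}E(x,y;z,\xi)\,\widehat V(\xi_j)\cdots\widehat V(\xi_1)\,d\xi ,
\end{equation}
where $\widehat V(\xi_l)=\int e^{-i\xi_l\cdot x}V\,dx$, and $E$ is the scalar kernel obtained by using $e^{i\xi_l\cdot x}$ in place of $V$ at the $l$-th stage. As in \eqref{crude}, $|E|\le C(|z|+|\xi|)^c$. The product of the Fourier transforms is $O((1+|\xi|)^{-r})$. So the region $|\xi|>|z|^{1/2}$ contributes $O(|z|^{-M})$ to $\chi\star K_j$, once $r$ exceeds a universal threshold. It remains to prove that
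\begin{equation}\label{E}
\chi\star E=O(|z|^{-\infty})\quad\text{uniformly for }|\xi|\le|z|^{1/2}.
\end{equation}

Let $Y$ be a small closed neighborhood of $y^0$ in $\dOm$, let $\mathfrak m$ be a finite measure on $Y$, and put $f=\delta(t)\mathfrak m$. Introduce variables $w=(w_1,\dots,w_j)\in\R^{dj}$ dual to $\xi$. Let $U_0=u_0\otimes\delta(w)$, where $u_0$ now has boundary value $f$. Define $U_l$, with zero boundary value and vanishing in the past, by
\[
(\partial_t^2-\Delta_x)U_l(t,x,w)=-U_{l-1}(t,x,w_1,\dots,w_l+x,\dots,w_j).
\]
These distributions have compact support in $w$. The Fourier transform of $\gaN U_j$ in $w$ is the time domain version of $\int E\,d\mathfrak m(y)$.

We regard the $U_l$ as constant in further variables $w'\in\R^{dj}$. They then solve the same equations for the operator $\partial_t^2-\Delta_x+\nabla_w\cdot\nabla_{w'}$, whose symbol is nondegenerate, so Theorem \ref{tMS} applies. The momenta $\xi,\xi'$ dual to $w,w'$ are constant on generalized bicharacteristics, and $\xi'=0$ on the wave front sets. The bicharacteristics with $\xi=\xi'=0$ are those of the wave equation. The shift $w_l\mapsto w_l+x$ adds $\xi_l$ to the momentum dual to $x$, so it leaves that momentum unchanged when $\xi=0$. By induction on $l$, the part of $\WF_b(U_l)$ where $\xi=0$ lies over the union of $\WF(f)$ and the forward generalized bicharacteristics issuing from it.

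If $Y$ is small, none of these comes near $x^0$ at a time in $\operatorname{supp}\chi$. Hence $\chi(t)e^{-\tau t}\gaN U_j$, localized near $x^0$, has no wave front at $\xi=0$. Its Fourier transform in $(t,x,w)$ therefore decays rapidly in a conic neighborhood of $\{\xi=0\}$. Inverting the transform in $x$ gives \eqref{E} for $\int E\,d\mathfrak m$, uniformly in $x$. By the uniform boundedness principle the constants are at most $C\|\mathfrak m\|$. Taking $\mathfrak m=\delta_y$ proves \eqref{E}.

{\em Step 2. Localization to the chord.} Let $\ell$ and $\theta_0$ be the length and the direction of $[y^0,x^0]$. Let $\Psi$ be a compactly supported pseudodifferential cutoff on $\R\times\dOm$. We take its symbol to equal $1$ near the two opposite covector directions over $(0,y^0)$ which launch the chord, and to have small conic support. Split the boundary data as $\Psi f+(1-\Psi)f$. The chord is the only generalized ray of length $\ell$ from $y^0$ to $x^0$. By compactness, if $Y$ and $\operatorname{supp}\chi$ are small, no ray issuing from $\WF((1-\Psi)f)$ comes near $x^0$ at a time in $\operatorname{supp}\chi$. Step 1 applies verbatim to the data $(1-\Psi)f$, and their contribution is negligible.

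{\em Step 3. Proof of (ii).} In boundary coordinates $x'$ near $y^0$ we can write $\theta\cdot(x-y)=\eta\cdot(x'-y')$. By transversality, $\theta\mapsto\eta$ is a diffeomorphism near $\theta_0\in S^{d-1}$. Thus, modulo a smooth function,
\[
\Psi(\delta(t)\delta_y)=\int_{|k|\ge1}\int_{S^{d-1}}e^{ik(\theta\cdot(x-y)-t)}\,b(x,y,\theta)\,|k|^{d-1}\,d\theta\,dk,
\]
for a suitable choice of $\Psi$. Here $b$ is smooth, is supported near $x=y^0$, $\theta=\theta_0$, and is positive at $(y^0,y^0,\theta_0)$.

Extend each plane wave into a thin tube around the chord, with the amplitude $\sum_{s\le s_0}(2ik)^{-s}A_s$, where
\[
\theta\cdot\nabla A_0=0,\qquad\theta\cdot\nabla A_s=(V-\Delta)A_{s-1}.
\]
On the boundary near $y^0$ we require $A_0=bI$ and $A_s=0$ for $s\ge1$. The part of $A_s$ of degree $j$ in $V$ vanishes for $s<j$. For $s=j$ it equals $A_0$ times the integral $X_j$ along the incoming segment. Near $x^0$ subtract the usual reflected wave, whose phase and amplitude agree with the incoming ones on $\dOm$. Its part of degree $j$ is also $O(k^{-j})$. Consequently, the part of degree $j$ of the normal derivative near $x^0$ has the amplitude
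\begin{equation}\label{amp}
2ik(\theta\cdot\nu)(2ik)^{-j}\big(A_0X_j+O(k^{-1})\big).
\end{equation}

Cut the approximate solution off for negative times, and cut the reflected wave off away from $x^0$. Integration by parts in $k$ shows that the resulting errors are regular up to a time beyond $\ell$. By the energy estimates for \eqref{wave}, the normal derivatives of the exact and approximate solutions differ there by a function with any prescribed number of continuous derivatives, provided $s_0$ and then $r$ are large. The required $s_0$ and $r$ depend only on that number and on $d,j$.

Finally, apply stationary phase to the $\theta$-integral of \eqref{amp}. The only critical point is $\theta=(x-y)/|x-y|$. It is nondegenerate, and the corresponding incoming segment is $[y,x]$. We gain the factor $k^{-(d-1)/2}$ times a nonzero scalar. Multiplication by $\chi(t)e^{-\tau t}$ changes the leading term by the factor $e^{-\tau|x-y|}$. This gives (ii).\qed

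\subsection{The proof of Lemma \ref{lB}}\label{s44}
Let $\mathcal A=\mu^{-1}\operatorname{div}(a\nabla\,\cdot\,)$, and let $u>0$ be the Poisson kernel of $\sigma^2-\mathcal A$ with pole $y$, so that $K(x,y;-\sigma^2)=\gaN u(x)$. Take a shortest geodesic from $y$ to $x$, of length $\ell$, and Fermi coordinates $(t,\eta)$ along it. In these coordinates the leading coefficients of $\mathcal A$ are $\delta^{ij}+O(|\eta|^2)$. Put $\vartheta(t)=t(\ell-t)/\ell$. By strict convexity and compactness, the distance from $(t,0)$ to $\dOm$ is at least $c\vartheta(t)$. Put $t_0=C_1/\sigma$ and $R=(\vartheta/\sigma)^{1/2}$. If $C_1$ is large, the set
\[
\Sigma=\{t_0\le t\le\ell-t_0,\ |\eta|\le R(t)\}
\]
lies in $\Om$. On it consider
\[
w=\phi(t)\psi(Y),\quad Y=\frac{\eta}{R(t)},\quad\psi=(1-|Y|^2)^2,\quad\phi=e^{-(\sigma+C_2)t}\Big(\frac{\ell-t}{t}\Big)^{c_2}.
\]
Since $\phi'/\phi=-\sigma-C_2-c_2/\vartheta$, a direct calculation gives
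\[
\frac{\vartheta}{\sigma\phi}(\mathcal A-\sigma^2)w=\Delta\psi+\vartheta'\,Y\cdot\nabla\psi+2c_2\psi+\big(2C_2+O(1)\big)\vartheta\psi+O\Big(\frac1{\sigma\vartheta}+R\Big),
\]
where the term $O(1)$ does not depend on $C_1,C_2$, and the last term does not depend on $C_1$. We have $|\vartheta'|\le1$, and $\Delta\psi=8$, $\nabla\psi=0$ on $|Y|=1$. So we can choose $c_2=c_2(d)$ such that the first three terms add up to at least $1$ on $|Y|\le1$. Choose $C_2$, then $C_1$, and then $\sigma$ large. We obtain $(\mathcal A-\sigma^2)w\ge0$ on $\Sigma$.

The face $t=t_0$ of $\Sigma$ lies at distance comparable to $1/\sigma$ from both $y$ and $\dOm$. Comparison with the Poisson kernel of an interior tangent ball of radius $1/\sigma$, followed by Harnack's inequality, gives $u\ge c$ on this face. The function $w-\phi(\ell-t_0)$ is again a subsolution, and it is nonpositive on the rest of $\partial\Sigma$. By the maximum principle,
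\[
u\ge c\,\frac{w-\phi(\ell-t_0)}{\phi(t_0)}\quad\text{on }\Sigma .
\]
At the point $(\ell-t_0-1/\sigma,0)$ we have $w\ge2\phi(\ell-t_0)$, and hence $u\ge c\sigma^{-2c_2}e^{-\sigma\ell}$. Harnack's inequality and Hopf's lemma near $x$, on the scale $1/\sigma$, give the same lower bound for $|\gaN u(x)|$.\qed

\end{document}
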